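# Splitting off surgery kernels in 4-manifolds with arbitrary fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freedman and Teichner proved that a 4-dimensional surgery problem is solvable up to normal bordism if its kernel is carried by a $\pi_1$-null submanifold $M$ with $H_2(M)=\phi_\omega(M)$. Krushkal reproved this with a finite bound on the depth in Dwyer's filtration. We prove that such a kernel is represented by embedded spheres in the given manifold, so it splits off as a connected sum of copies of $S^2\times S^2$. We also allow $\pi_1M$ to map into any finitely presented, good, commensurated subgroup. The main step is a disc embedding theorem with no hypothesis on the ambient fundamental group. It removes the s-cobordism from the Freedman–Quinn theorem on $\pi_1$-null spheres.

## 1. Introduction

Throughout, $N$ is a connected, based, topological 4-manifold, possibly with boundary. We write $\pi=\pi_1N$ and let $\widetilde N$ be the universal cover. A group is *good* if it has the $\pi_1$-null disc property of [FT1]; see [PRT, Definition 3.2].

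Let $\gamma_k$ denote the lower central series. Dwyer's filtration [D] of a connected space $X$ is
$$\phi_k(X)=\ker\big(H_2(X)\to H_2(\pi_1X/\gamma_{k-1}\pi_1X)\big),\qquad \phi_\omega(X)=\bigcap_k\phi_k(X).$$
For a disconnected space, take the sum over components.

### Previous results

If $\pi$ is good, immersed discs with vanishing intersection numbers and framed algebraic duals can be replaced by embedded discs [FQ, §5.1], [PRT]. Groups of subexponential growth are good [FT1], [KQ]. A recent preprint [O] gives a counterexample to disc embedding for general $\pi$, and deduces that no group containing a nonabelian free group is good. We do not use [O].

For arbitrary $\pi$, the best results I know on $\pi_1$-null surgery kernels are the following.

* **Freedman–Quinn** [FQ, Chapter 6]. A $\pi_1$-null union of transverse pairs of spheres with algebraically trivial extra intersections is *s-cobordant* to an embedding.
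* **Freedman–Teichner** [FT2, Theorem 1.1]. Suppose a hyperbolic surgery kernel is represented by a $\pi_1$-null submanifold $M$ with $H_2(M)=\phi_\omega(M)$. Then the normal map is *normally bordant* to a simple homotopy equivalence.
* **Krushkal** [K1]. The same holds if $H_2(M)=\phi_{m+1}(M)$. Here $m$ counts the elements of $\pi$ arising from the intersections of null-homotopies of generators of $\pi_1M$ with each other and with $M$.

Related work includes [K2], [KL] and [CKP]. The three theorems above allow $N$ to be replaced by another manifold. Since the s-cobordism theorem is unavailable for general $\pi$, they do not give embedded spheres in $N$.

### New results

A subgroup $\Gamma\le\pi$ is *commensurated* if $\Gamma\cap h\Gamma h^{-1}$ has finite index in $\Gamma$ for every $h\in\pi$. Equivalently, every double coset $\Gamma h\Gamma$ is a finite union of left cosets. Good commensurated subgroups include:

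* the trivial subgroup and every finite subgroup;
* every good normal subgroup, such as the centre;
* the subgroup $\langle a\rangle$ of $\langle a,t\mid ta^2t^{-1}=a^3\rangle$.

A connected open set $V\subset N$ containing the base point is **$\Gamma$-small** if the image of $\pi_1V\to\pi$ lies in $\Gamma$. For $\Gamma=1$ this says that $V$ is $\pi_1$-null.

A **system** $(f,g)$ consists of properly immersed discs $f_1,\dots,f_n$ with disjoint embedded boundaries, and immersed spheres $g_1,\dots,g_n$ with trivial normal bundles. All are in general position and have whiskers. The system is **admissible** in $N$ if Wall's intersection numbers over $\mathbb Z\pi$ satisfy
$$\lambda(f_i,f_j)=0\ \ (i\ne j),\qquad \mu(f_i)=0,\qquad \lambda(f_i,g_j)=\delta_{ij}.$$

**Theorem A.** *Let $\Gamma\le\pi$ be good and commensurated. Let $(f,g)$ be admissible in $N$, and suppose that it lies, with its whiskers, in a $\Gamma$-small open set. Then the $f_i$ are homotopic rel boundary in $N$ to disjoint locally flat embedded discs with the same framed boundaries. These discs have geometrically dual spheres homotopic to the $g_i$.*

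The case $\Gamma=\pi$ is the disc embedding theorem for good groups. To my knowledge, the case $\Gamma=1$ is already new. The point is that the intersection numbers need only vanish over $\mathbb Z\pi$, not over the group ring of the small open set.

Classes $a_1,b_1,\dots,a_n,b_n\in\pi_2N$ form a *hyperbolic family* if they are represented by framed immersed spheres with $\mu=0$, with $\lambda(a_i,a_j)=\lambda(b_i,b_j)=0$, and with $\lambda(a_i,b_j)=\delta_{ij}$.

Let $q\colon N_\Gamma=\Gamma\backslash\widetilde N\to N$ be the cover belonging to $\Gamma$. A *$\Gamma$-submanifold* is a compact codimension-zero submanifold $M\subset\operatorname{int}N$ together with a lift of the inclusion to $N_\Gamma$. We write $\widetilde M\subset\widetilde N$ for the preimage of the lifted copy. For $\Gamma=1$, this means that $M$ is $\pi_1$-null, and $\widetilde M\cong M$.

**Theorem B.** *Let $\Gamma\le\pi$ be good and commensurated. For a hyperbolic family $\{a_i,b_i\}$, the following are equivalent.*

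*(a) The family is represented by locally flat framed embedded spheres in $N$ which are disjoint, except that $a_i$ meets $b_i$ transversely in one point. Thus the family splits off: $N\cong N'\,\#\,n(S^2\times S^2)$.*

*(b) The family lies in the image of $\pi_2V$ for some $\Gamma$-small open set $V$.*

*If $\Gamma$ is finitely presented, they are also equivalent to:*

*(c) The family lies in the image of $\phi_\omega(\widetilde M)\to H_2(\widetilde N)=\pi_2N$ for some $\Gamma$-submanifold $M$.*

*In (c), one may replace $\phi_\omega$ by $\phi_{m+1}$, for an integer $m$ depending only on the $\Gamma$-submanifold $M\subset N$. For $\Gamma=1$, Krushkal's integer $m$ suffices.*

**Corollary C.** *Let $N\to X$ be a degree one normal map from a compact 4-manifold to a Poincaré pair. Assume it is a $\pi_1$-isomorphism and a simple $\mathbb Z\pi$-homology equivalence on the boundary. Suppose its kernel has a preferred hyperbolic basis satisfying (b) or (c), with $\Gamma$ as in Theorem B. Then $N\cong N'\,\#\,n(S^2\times S^2)$, and surgery on embedded spheres in $N$ gives a simple homotopy equivalence $N'\to X$.*

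With $\Gamma=1$, this has the hypotheses of the Freedman–Teichner and Krushkal theorems and a stronger conclusion. By Theorem B, the Dwyer condition on the classes is also necessary for that conclusion. Allowing general $\Gamma$ weakens the hypothesis, and puts these theorems and surgery for good groups into one statement.

### Method

We enlarge the small open set, keeping it small, until the system can be made admissible inside it. To do so, we puncture null-homotopies where they would destroy smallness, and colour the punctures by cosets of $\Gamma$. The remaining intersection numbers can be pushed into a high power of the ideal generated by the punctures. There, every term repeats a colour and can be cancelled using a Brunnian link.

Sorting intersections by group element and applying the pigeonhole principle is Krushkal's idea [K1]. The use of finger moves and nilpotence comes from [Ca], [Mi] and [FT2]. The spheres of Lemma 3.1 are analogous to the Whitney and accessory spheres of [ST].

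## 2. Preliminaries

**Smoothing and general position.** Deleting an interior point of a 4-manifold changes neither $\pi_1$ nor $\pi_2$, and makes a connected 4-manifold smoothable [FQ, §8.2]. So we assume $N$ is smooth. Within the given open set, we replace the discs and spheres by smooth generic immersions with the same relative homotopy classes, boundary framings and normal Euler numbers.

Maps of complexes are piecewise smooth. A map of a finite 2-complex to $N$ is *generic* if it is injective apart from finitely many transverse double points between interior points of 2-cells.

**Clean sets.** Call a compact subset of $N_\Gamma$ *clean* if $q$ is injective on it. Then $q$ is injective on a neighbourhood of it. Hence a connected clean set containing the base point projects into a $\Gamma$-small open set.

**Intersection numbers.** Group rings carry the involution $\bar h=w_1(h)h^{-1}$, and $*$ denotes conjugate transpose. We use Wall's identities [W, Theorem 5.2], with $\lambda(ua,vb)=u\lambda(a,b)\bar v$. Adding a framed sphere to a disc means tubing into it, which preserves the framed boundary.

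Given a system, put $\Lambda_{ij}=\lambda(f_i,g_j)$. Choose a matrix $\Phi$ with $\Phi_{ij}+\overline{\Phi_{ji}}=\lambda(f_i,f_j)$ for $i\neq j$, and with $\Phi_{ii}$ representing $\mu(f_i)$. Choose $\Psi$ in the same way for $g$. After replacing $f$ by $f+Sg$, for a matrix $S$ over the group ring, we may take
$$\Phi'=\Phi+\Lambda S^*+S\Psi S^*,\qquad \Lambda'=\Lambda+S(\Psi+\Psi^*).\tag{1}$$

**Lemma 2.1.** *Suppose a group $A$ is generated by $m$ conjugation-invariant subsets. Then every element of $\gamma_{m+1}A$ is a product of commutators $[z,z']$ with $z,z'$ in the same subset.*

*Proof.* Such products form a normal subgroup. The quotient is a product of $m$ abelian normal subgroups. By Fitting's theorem it is nilpotent of class at most $m$. ∎

We use the following form of Freedman's theorem.

**Theorem F** ([FQ, Chapters 2–5], [BKKPR]; see [CP, Theorem 3.4] for the formulation using the image of $\pi_1$). *Let $G^c$ be a properly immersed union-of-discs-like capped grope of height at least 2 in a 4-manifold $W$. Suppose its first stage has geometrically dual framed spheres which miss the rest of $G^c$. Suppose $G^c$ lies in a connected open set whose fundamental group maps into a good subgroup of $\pi_1W$. Then the framed boundary of $G^c$ bounds disjoint locally flat framed discs in $W$.*

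We recall why only the image of $\pi_1$ matters, and why orientability is not needed. After raising the height and separating the caps, one uses goodness of the image to make the double point loops of the caps trivial in $W$. Their null-homotopies are cleared off the capped grope by pushing down and tubing into the duals. The result is a one-storey capped tower with at least four surface stages, and its neighbourhood contains the required discs.

The next statement is what the standard proof of disc embedding gives. We include the deduction in order to show where each step takes place.

**Proposition 2.2.** *Let $\Gamma$ be good and let $U\subset N$ be $\Gamma$-small. If $(f,g)$ is admissible in $U$, that is, over $\mathbb Z\pi_1U$, then the conclusion of Theorem A holds.*

*Proof.* We first work in $U$, using the moves of [FQ, Chapters 1–2]. Make $f$ and $g$ geometrically dual by regular homotopies. Pair the double points of $f$ by framed Whitney discs, and tube these into $g$ so that their interiors miss $f$. Now tube $f$ along one arc of each Whitney circle.

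This gives a union $\Sigma_1$ of disjoint embedded surfaces with the framed boundary of $f$ and with geometric duals $g$. Its components lift to the universal cover, where they are homologous rel boundary to the $f_i$. It has a full set of framed caps: the Whitney discs, and the meridian discs of the tubes, the latter tubed into $g$. The caps lie in the exterior $U_1$ of $\Sigma_1$. Because of the duals, $\pi_1U_1=\pi_1U$.

Let $C,C'$ be dual caps. The normal circle bundle of $\Sigma_1$ over a parallel of $\partial C'$ is a torus, which meets the caps in a single point of $C$. Using different radii, we may take all these tori disjoint. Compress this torus with two parallel copies of $C'$ to get a framed sphere $t_C$.

All further intersections involving the $t_C$ occur in pairs coming from two oppositely oriented parallel caps. The group elements of such a pair differ by a meridian of $\Sigma_1$, which is trivial in $\pi_1U_1$. So, with suitable whiskers and orientations,
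$$\lambda(C,t_D)=\delta_{CD},\qquad \lambda(t_C,t_D)=0=\mu(t_C).$$
By (1) with $S=-\Phi^*$, adding copies of the $t_C$ to the caps produces an admissible system in $U_1$.

The construction can therefore be repeated, giving stages $\Sigma_2,\Sigma_3,\Sigma_4$ and caps for $\Sigma_4$. Tube the duals of $\Sigma_2$ into those of $\Sigma_3$, and then into those of $\Sigma_4$, so that they miss these two stages. Contract $\Sigma_4$ and push the duals off the contraction. We obtain a capped grope of height 2 in $U_1$, with geometric duals, attached to a full symplectic basis of $\Sigma_1$.

The exterior of $\Sigma_1$ in $N$ has fundamental group $\pi$, so Theorem F applies there. It gives $\Sigma_1$ a full set of disjoint, framed, locally flat caps. Make $g$ transverse to them [FQ, §9.5], contract $\Sigma_1$, and push $g$ off the contraction [FQ, §2.3]. The result is a family of disjoint embedded discs with geometric duals homotopic to the $g_i$. The discs are homologous rel boundary to the $f_i$ in $\widetilde N$, hence homotopic to them rel boundary. ∎

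## 3. A local model

Let $B=D^2\times D^2$ and $P_0=\{\text{two points}\}\times D^2$. Then $\ell=\partial P_0$ is a two-component unlink in $\partial B=S^3$. The groups $\pi_1(\partial B\setminus\ell)\cong\pi_1(B\setminus P_0)$ are free on the standard meridians $x,y$.

**Lemma 3.1.** *For each of the following two properties, $\ell$ bounds a pair $Q$ of singular discs in $B$ with that property. The discs may meet each other, and $Q\cap\partial B=\ell$.*

*(T) The elements $x$ and $y$ commute in $\pi_1(B\setminus Q)$.*

*(S) There are whiskered spheres $s,s'$ in $\operatorname{int}B\setminus Q$, each embedded with trivial normal bundle, such that $\lambda(s,s')=(x-1)(y-1)$ in $\mathbb Z\pi_1(B\setminus Q)$.*

*Proof.* For (T), do a finger move between the two discs of $P_0$ along the straight arc joining them. This is Casson's observation [Ca].

For (S), take a pure braid with three straight strands, with meridians $x,y,\nu$, and a fourth strand tracing the word $[x,[y,\nu]]$. Here $[u,v]=uvu^{-1}v^{-1}$. The closure is a link $\ell\cup c\cup c'$, where $\nu$ is the meridian of $c$. Deleting any strand makes the braid trivial, so every proper sublink is an unlink.

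Choose embedded spanning discs $D$ for $c$ and $D'$ for $c'$ in $S^3\setminus\ell$, with $D$ the standard one. The curve $c'$ represents
$$xy\,\nu\,y^{-1}\nu^{-1}x^{-1}\,\nu\,y\,\nu^{-1}y^{-1}.$$
Reading off the occurrences of $\nu^{\pm1}$ shows that the equivariant intersection number of $c'$ with $D$ in $S^3\setminus\ell$ is
$$xy-x+1-y=(x-1)(y-1).$$

Write $B=(S^3\times[0,1])\cup B'$, where $S^3\times0=\partial B$ and $B'$ is an inner ball. The unlink $c\cup c'$ bounds disjoint properly embedded discs $E,E'$ in $B'$. Put
$$s=(D'\times\tfrac14)\cup(c'\times[\tfrac14,1])\cup E',\qquad s'=(D\times\tfrac12)\cup(c\times[\tfrac12,1])\cup E.$$
Each is an embedded sphere in a ball, so has trivial normal bundle. They meet exactly in $(c'\cap D)\times\frac12$. This gives the stated value of $\lambda$, for suitable whiskers and orientations.

Each component of $\ell$ is null-homotopic in $S^3\setminus(c\cup c')$, since proper sublinks are unlinks. Let $Q$ be $\ell\times[0,1]$ together with these null-homotopies, placed in $S^3\times1$. Then $Q$ misses $s\cup s'$. ∎

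## 4. Puncturing a 2-complex

Let $X$ be a finite connected 2-complex with a base vertex. Let $\hat\varphi\colon X\to N_\Gamma$ be a based map such that $\varphi=q\hat\varphi$ is generic. Call a double point $\varphi(u)=\varphi(v)$ *bad* if $\hat\varphi(u)\ne\hat\varphi(v)$.

Order the two preimages of each bad double point as $(u_j,v_j)$. Choose small disjoint open discs $d_j\ni u_j$ and $e_j\ni v_j$ inside 2-cells, containing no other preimages of double points. Put
$$Y=X\setminus\bigcup d_j,\qquad Y^*=X\setminus\bigcup e_j,\qquad Y_0=Y\cap Y^*,\qquad G=\pi_1Y.$$
Both $\hat\varphi(Y)$ and $\hat\varphi(Y^*)$ are clean.

A *meridian* is specified by a path $\alpha$ which runs in $Y_0$ from the base point to some $\partial d_j$, and then radially to $u_j$. It determines an element $z\in G$, the loop that goes once around $\partial d_j$, based along $\alpha$. We denote the meridian by $z$ as well. Its **colour** is the coset
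$$[\varphi(\alpha)\,\varphi(\beta)^{-1}]\,\Gamma\in\pi/\Gamma,$$
where $\beta$ is any path in $X$ from the base point to $v_j$. This does not depend on $\beta$.

The meridians generate $R=\ker(G\to\pi_1X)$. Conjugating a meridian by $w\in G$ multiplies its colour on the left by $\varphi_*(w)\in\Gamma$. In particular, conjugation by $R$ preserves colours. If $\Gamma$ is commensurated, there are only finitely many colours.

**Lemma 4.1.** *Let $(z_l,z_l')$ be finitely many pairs of meridians, where $z_l$ and $z_l'$ have the same colour. There are a $\Gamma$-small open set $U$ and a map $\psi\colon Y\to U$ such that:*

* *$\psi=\varphi$ on $Y_0$, and $\psi$ is homotopic to $\varphi|Y$ in $N$ rel $Y_0$;*
* *$\psi(Y\setminus Y_0)$ misses $\varphi(Y_0)$.*

*In addition, either one of the following can be arranged.*

*(T) For each $l$ there is a based map of a torus to $U$, null-homotopic in $N$, which sends the standard generators to $\psi_*z_l$ and $\psi_*z_l'$.*

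*(S) For each $l$ there are whiskered spheres $s_l,s_l'$ in $U$, each embedded, framed and null-homotopic in $N$, with*
$$\lambda(s_l,s_l')=(\psi_*z_l-1)(\psi_*z_l'-1)\in\mathbb Z\pi_1U.$$
*The sets $s_l\cup s_l'$ are disjoint from each other and from $\psi(Y)$.*

*Proof.* Since $\hat\varphi(Y^*)$ is clean, there is a connected open neighbourhood $O$ of $\varphi(Y^*)$ with a section $\sigma\colon O\to N_\Gamma$ of $q$ such that $\sigma\varphi=\hat\varphi$ on $Y^*$. Define
$$P=\{\varphi(t): t\in\varphi^{-1}(O),\ \hat\varphi(t)\ne\sigma\varphi(t)\}.$$
The set of such $t$ is open and closed in $\varphi^{-1}(O)$, lies in $\bigcup e_j$, and contains every $v_j$. So $P$ is an embedded surface which is closed in $O$. It meets $\varphi(Y^*)$ exactly at the bad double points. Thus $\varphi(Y_0)\subset O\setminus P$, and $\varphi$ takes our meridians to based meridians of $P$ in the usual sense.

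*Choosing balls.* Let $z_l,z_l'$ be specified by paths $\alpha,\alpha'$ ending at $u_j,u_{j'}$. The path $\varphi(\alpha)^{-1}\varphi(\alpha')$ runs in $O$ from $P$ to $P$. Perturb these paths, moving their endpoints slightly within $P$ and keeping their interiors off $P$. We obtain disjoint embedded arcs which meet $\varphi(X)$ only at their endpoints.

Thin neighbourhoods of these arcs are disjoint balls $B_l\subset O$. Each meets $\varphi(X)$ in just two small discs of $P$, and $(B_l,B_l\cap P)\cong(B,P_0)$. For a suitable base path, the generators $x,y$ represent $\varphi(z_l)^{\pm1}$ and $\varphi(z_l')^{\pm1}$ in $\pi_1(O\setminus P)$.

Put $O'=O\setminus(P\cup\bigcup\operatorname{int}B_l)$. By van Kampen's theorem, $\pi_1O'\to\pi_1(O\setminus P)$ is an isomorphism. So the base paths, and the homotopies giving these identifications, can be chosen in $O'$.

*Using the colours.* Let $\beta,\beta'$ be paths in $X$ from the base point to $v_j,v_{j'}$. Equality of the two colours says that
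$$[\varphi(\beta)\,\varphi(\alpha)^{-1}\varphi(\alpha')\,\varphi(\beta')^{-1}]\in\Gamma.$$
Hence the lift of $\varphi(\alpha)^{-1}\varphi(\alpha')$ that starts at $\hat\varphi(v_j)$ ends at $\hat\varphi(v_{j'})$. Therefore $\hat\varphi$ carries both discs of $\varphi^{-1}(B_l)$ into the *same* component $B_l^\sharp$ of $q^{-1}(B_l)$.

In each $B_l$, replace the two discs by the singular discs $Q_l$ of Lemma 3.1. This defines $\psi$. It has a lift $\hat\psi\colon Y\to N_\Gamma$ which sends the new discs into $B_l^\sharp$ and agrees with $\hat\varphi$ elsewhere. The two listed properties of $\psi$ hold because the changes take place in balls missing $\varphi(Y_0)$.

*Smallness.* Choose a compact connected set
$$K\subset O'\cup\bigcup_l(B_l\setminus Q_l)$$
containing the base point, the base paths and the homotopies above. Include in $K$ the tori or whiskered spheres supplied by Lemma 3.1, and the finitely many homotopies needed to compute $\lambda(s_l,s_l')$.

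We claim that $\hat\psi(Y)\cup\sigma(K)$ is clean. Over a point of $B_l$, the set $\hat\psi(Y)$ has at most one point, which lies in $B_l^\sharp$. Such a point lies over $Q_l$, which misses $K$. Over a point outside the balls, $\hat\psi(Y)$ agrees with the clean set $\hat\varphi(Y)$. If that point lies in both $\varphi(Y)$ and $K$, then it is in $O\setminus P$, so its two lifts agree by the definition of $P$. This proves the claim.

Let $U$ be a $\Gamma$-small neighbourhood of $\psi(Y)\cup K$. It remains to remove the exponents $\pm1$. In case (T), reparametrize the tori. In case (S), use
$$z^{-1}-1=-z^{-1}(z-1)=-(z-1)z^{-1}$$
and change the whiskers and orientations of the spheres. ∎

**Lemma 4.2.** *Let $J\subset\mathbb ZG$ be the two-sided ideal generated by the elements $z-1$, for $z$ a meridian. If there are fewer than $k$ colours, then every element of $J^k$ is a finite sum of terms*
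$$u(z-1)(z'-1)\bar v,$$
*where $u,v\in\mathbb ZG$ and $z,z'$ are meridians of the same colour.*

*Proof.* Conjugates of meridians are meridians. So $J^k$ is additively generated by products $(z_1-1)\cdots(z_k-1)w$ with $w\in G$. Two of the meridians, say $z_a$ and $z_b$ with $a<b$, have the same colour. Expand the factors between them as a signed sum of elements $r\in R$. Then
$$(z_a-1)\,r\,(z_b-1)=(z_a-1)(rz_br^{-1}-1)\,r,$$
and $rz_br^{-1}$ has the same colour as $z_b$. ∎

## 5. Proof of Theorem A

Call the quantities
$$\lambda(f_i,f_j)\ (i<j),\qquad \mu(f_i),\qquad \lambda(f_i,g_j)-\delta_{ij}$$
the *defects* of the system. They are computed from double point loops. So they are defined, naturally, over the group ring of any connected polyhedron or open set containing the system and its whiskers.

We will make the defects vanish in some $\Gamma$-small open set, without changing the framed boundaries or the homotopy classes in $N$. Proposition 2.2 then finishes the proof.

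### Step 0. Fixing the constants

Let $V$ be a $\Gamma$-small open set containing the system. After shrinking $V$, we may assume that its based lift to $N_\Gamma$ is relatively compact.

Over $\mathbb Z\pi_1V$, the defects lie in the kernel of $\rho\colon\mathbb Z\pi_1V\to\mathbb Z\pi$. For $\mu(f_i)$ we mean that some representative does. Indeed, any representative maps to an element $t-\bar t$. We may discard the terms of $t$ outside $\rho(\pi_1V)$, lift the rest, and correct the representative accordingly.

The ideal $\ker\rho$ is generated by the elements $\kappa-1$ with $\kappa\in\ker(\pi_1V\to\pi)$. So there are finitely many based loops $\kappa_1,\dots,\kappa_r$ in $V$, null-homotopic in $N$, such that all defects lie in the two-sided ideal $I$ generated by the $\kappa_a-1$. Note that $\bar I=I$.

Choose a connected, relatively compact open set $\Omega\subset N_\Gamma$ containing the lift of $V$ and null-homotopies of the lifted $\kappa_a$. Let $\widetilde\Omega\subset\widetilde N$ be its full preimage, and put
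$$\Theta=\{h\in\pi: h\widetilde\Omega\cap\widetilde\Omega\neq\emptyset\}.$$
Then $\Theta=\Theta^{-1}=\Gamma\Theta\Gamma$. By relative compactness and proper discontinuity, $\Theta$ is a finite union of double cosets. Since $\Gamma$ is commensurated, $d=|\Theta/\Gamma|$ is finite. Also $|\Theta^3/\Gamma|\le d^3$.

Put $\widetilde\Omega'=\Theta\widetilde\Omega$. This set is $\Gamma$-invariant, so it is the preimage of an open set $\Omega'\subset N_\Gamma$. It satisfies
$$h\widetilde\Omega'\cap\widetilde\Omega'\ne\emptyset\ \Longrightarrow\ h\in\Theta^3.\tag{2}$$
Set $k=d^3+1$. These choices remain fixed from now on.

Let $W$ be a connected open set or polyhedron containing a system, its whiskers and the loops $\kappa_a$. Say that the system has *order $k$ in $W$* if its defects lie in the $k$-th power of the ideal of $\mathbb Z\pi_1W$ generated by the $\kappa_a-1$.

This property is witnessed by finitely many loops and homotopies. So if it holds in an open set $W$, it holds in some compact connected 2-dimensional polyhedron in $W$. We call such a polyhedron a *carrier*.

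### Step 1. Achieving order $k$ in $V$

Initially we may choose $\Phi$ with entries in $I$, and $\Lambda\equiv1 \pmod I$. Suppose $\Phi$ has entries in $I^t$, where $t\ge1$. Apply (1) with $S=-\Phi^*$. Then
$$\Phi'=(1-\Lambda)\Phi+\Phi^*\Psi\Phi$$
has entries in $I^{t+1}$, and still $\Lambda'\equiv 1\pmod I$. Repeat until $\Phi$ has entries in $I^k$.

Now write $\Lambda=1-D$, and replace $g$ by $Tg$, where $T^*=1+D+\dots+D^{k-1}$. This replaces $\Lambda$ by $1-D^k$.

The new system, still called $(f,g)$, has order $k$ in $V$. Since $\rho(I)=0$, its homotopy classes in $N$ are unchanged. By general position, the union $F$ of the discs misses the loops $\kappa_a$. Choose a carrier $X_1\subset V$.

### Step 2. Moving the null-homotopies off the discs

**Claim.** *After finger moves on $f$, the system has order $k$ in a $\Gamma$-small open set $V_1$ whose based lift lies in $\Omega'$. Moreover, each lifted $\kappa_a$ is null-homotopic in $\Omega'\setminus q^{-1}(F')$, where $F'$ is the new union of the discs.*

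Let $m_i\in\pi_1(V\setminus F)$ be the meridian of $f_i$ at its whisker. Let $\mathcal M$ be the normal closure of the $m_i$, and let $\mathcal K$ be the normal closure of the $m_i$ and the $\kappa_a$. Then $\mathcal M/[\mathcal M,\mathcal K]$ is a module over $\mathbb Z\pi_1V/I$, generated by the $m_i$.

Puncturing $g_j$ where it meets $F$ gives a relation in this module. Its coefficients are the $\lambda(g_j,f_i)$, up to orientation conventions. These equal $\delta_{ij}$ modulo $I$, so the relation says $m_j=0$. Therefore
$$\mathcal M=[\mathcal M,\mathcal K],\qquad\text{and so}\qquad \mathcal M\subset\gamma_{d+1}\mathcal K.\tag{3}$$

Let $\widetilde\Omega_0$ be the base component of $\widetilde\Omega$. The preimage $\widetilde F\subset\widetilde N$ of $F$ is the union of the translates $h\tilde f_i$ of the whiskered lifts. Label $h\tilde f_i$ by the coset $h\Gamma$. If it meets $\widetilde\Omega_0$, then $h\in\Theta$. Hence
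$$A=\ker\big(\pi_1(\widetilde\Omega_0\setminus\widetilde F)\to\pi_1\widetilde\Omega_0\big)$$
is generated by meridians of $\widetilde F$ carrying at most $d$ labels.

Loops in $\mathcal K$ lift to null-homotopic loops in $\Omega$, so lifting defines a homomorphism $\mathcal K\to A$. By (3) and Lemma 2.1, each lifted meridian $\tilde m_i$ is a finite product of commutators of pairs of meridians with the same label.

For each of these commutators, join the two sheets by the arc in $\widetilde\Omega_0$ that follows the two basing paths. By general position, these arcs project to disjoint embedded arcs $\omega$ in $N$ which meet $X_1$ only at their endpoints. Let $B_\omega$ be disjoint thin balls around them, so that $(B_\omega,B_\omega\cap F)\cong(B,P_0)$. The commutator is freely homotopic in $\widetilde\Omega_0\setminus\widetilde F$ to a lift of a loop
$$c_\omega=[x^{\pm1},y^{\pm1}]\subset \partial B_\omega\setminus F,$$
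and the corresponding lift of $B_\omega$ lies in $\widetilde\Omega_0$. So $\tilde m_i$ bounds a singular planar surface in $\widetilde\Omega_0\setminus\widetilde F$ whose other boundary curves are such lifts.

The lift $\tilde\kappa_a$ bounds a singular disc in $\widetilde\Omega_0$. Puncture it where it meets $\widetilde F$. Each new boundary curve is a meridian of some $h\tilde f_i$ with $h\in\Theta$. It is freely homotopic to $h\tilde m_i^{\pm1}$ in $h\widetilde\Omega_0\setminus\widetilde F$. Attach the $h$-translate of the planar surface just constructed. Thus $\tilde\kappa_a$ bounds a singular planar surface in $\widetilde\Omega'\setminus\widetilde F$. Its other boundary curves are lifts of the $c_\omega$, in lifts of the $B_\omega$ contained in $\widetilde\Omega'$. By general position, the projections of these surfaces miss all the arcs $\omega$.

Each chosen arc in $\widetilde\Omega_0$ joins sheets $h\tilde f_i$ and $h'\tilde f_j$ with $h\in\Theta$ and $h^{-1}h'\in\Gamma$. Its $h^{-1}$-translate lies in $\widetilde\Omega'$, and projects to an arc in $N_\Gamma$ with both ends on the based lift of $X_1$. So $X_1\cup\bigcup\omega$ has a clean lift in $\Omega'$. Let $V_1$ be a thin $\Gamma$-small neighbourhood of $X_1\cup\bigcup\omega$ whose lift lies in $\Omega'$.

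Do finger moves along the arcs $\omega$, inside $V_1\cap B_\omega$, thin enough to miss the projected planar surfaces. The system has order $k$ in $V_1$, because $X_1\subset V_1$ and regular homotopy preserves the defects. By Lemma 3.1(T), each $c_\omega$ is now null-homotopic in $B_\omega\setminus F'$. Capping off the planar surfaces and projecting to $N_\Gamma$ proves the Claim.

### Step 3. Cancelling the defects

Choose a carrier $X_2\subset V_1$ for the new system. Form $X$ by attaching a 2-cell to $X_2$ along each $\kappa_a$. Define $\hat\varphi\colon X\to\Omega'$ by the based lift on $X_2$ and by the null-homotopies of the Claim on the new cells. Perturb the new cells so that $\varphi=q\hat\varphi$ is generic. Their images still miss $F'$.

Since $X_2$ is embedded, every double point involves a new cell. Choose every $u_j$ in a new cell, and use the notation of Section 4. Then $X_2\subset Y$. No double point of $\varphi$ lies on $F'$, so we may assume that $F'$ and all the whiskers lie in $Y_0$.

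We bound the number of colours. Paths $\alpha,\beta$ in $X$ from the base point give lifted paths in $\widetilde\Omega'$. If their images in $N$ have the same endpoint, then $[\varphi(\alpha)\varphi(\beta)^{-1}]$ carries one lifted endpoint to the other. By (2), all colours lie in $\Theta^3/\Gamma$. So there are at most $d^3<k$ of them.

Each $\kappa_a$ lies in $R=\ker(G\to\pi_1X)$, so $\kappa_a-1\in J$. The defects therefore map into $J^k\subset\mathbb ZG$. By Lemma 4.2, each defect is a finite sum of terms
$$\xi_l\,(z_l-1)(z_l'-1)\,\bar\eta_l,\qquad \xi_l,\eta_l\in\mathbb ZG,\tag{4}$$
where $z_l$ and $z_l'$ have the same colour. Use a separate index $l$ for every term of every defect, and apply Lemma 4.1(S) to these pairs. We obtain $U$, $\psi$, and spheres $s_l,s_l'$.

The map $\psi$ leaves the discs and the whiskers unchanged. It may change the $g_j$ on small discs, but it preserves their homotopy classes in $N$ and their intersection points with the $f_i$. Make the $\psi g_j$ generic by a small homotopy. Their normal Euler numbers are even, since $w_2$ is a homotopy invariant, so local cusps make their normal bundles trivial. We now have a system in $U$ whose defects are the images under $\psi_*$ of the previous ones. It is disjoint from all the $s_l$ and $s_l'$.

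Each defect involves an ordered pair of surfaces: $(f_i,f_j)$, $(f_i,f_i)$ or $(f_i,g_j)$. For each of its terms (4), add $-\psi_*(\xi_l)s_l$ to the first surface and $\psi_*(\eta_l)s_l'$ to the second.

The spheres $s_l,s_l'$ are embedded and framed. They miss the system, and pairs with different indices miss each other. By Wall's identities, the only effect of this addition on the defects is to add
$$-\psi_*(\xi_l)\,\lambda(s_l,s_l')\,\overline{\psi_*(\eta_l)}$$
to the defect in question. This cancels the image of (4).

The resulting system is admissible in $U$. The added spheres are framed and null-homotopic in $N$, so the framed boundaries and the homotopy classes in $N$ are unchanged. Proposition 2.2 completes the proof of Theorem A. ∎

## 6. Dwyer's filtration

**Proposition 6.1.** *Let $\Gamma\le\pi$ be finitely presented and commensurated, and let $M$ be a $\Gamma$-submanifold. There is an integer $m$ such that every finite set of classes in the image of $\phi_{m+1}(\widetilde M)\to\pi_2N$ lies in the image of $\pi_2U$ for some $\Gamma$-small open set $U$. For $\Gamma=1$, Krushkal's integer suffices.*

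*Proof.* The compact manifold $M$ has finite homotopy type. Choose a finite 2-complex $L$ with a map to $\operatorname{int}M$ which is bijective on components and 2-connected on each. Let $\widetilde L$ be the pullback of $\widetilde M$. Then $\widetilde L\to\widetilde M$ is a $\pi_1$-isomorphism on each component and is onto on $H_2$. So $\phi_k(\widetilde L)\to\phi_k(\widetilde M)$ is onto for every $k$.

Add a base vertex and finitely many 1-cells and 2-cells to $L$, to obtain a connected complex $X$ and an extension $\hat\varphi\colon X\to N_\Gamma$ inducing $\pi_1X\cong\Gamma$. This is possible because $\Gamma$ is finitely presented. Make $\varphi$ generic, keeping $L$ in $M$.

No double point between two cells of $L$ is bad, so we may choose every $u_j$ in a new cell. Then $L\subset Y$. Let $m\ge1$ be an upper bound for the number of colours.

Suppose $\Gamma=1$ and $M$ is connected, as in [K1]. Take $L$ to contain the chosen generating loops of $\pi_1M$, and use their null-homotopies as the new 2-cells. The colours are then nontrivial elements arising from intersections of the null-homotopies with each other or with $M$. So Krushkal's count bounds their number.

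Return to the general case. Let $\widetilde Y$ be the cover of $Y$ with group $R=\ker(G\to\Gamma)$. It contains $\widetilde L$, so by naturality each of our classes comes from some $a\in\phi_{m+1}(\widetilde Y)$.

Write $R=\mathcal F/\mathcal S$, where $\mathcal F$ is free on the set of meridians. Hopf's formula gives
$$H_2(R)=\frac{\mathcal S\cap\gamma_2\mathcal F}{[\mathcal F,\mathcal S]},\qquad H_2(R/\gamma_mR)=\frac{\mathcal S\,\gamma_m\mathcal F\cap\gamma_2\mathcal F}{[\mathcal F,\mathcal S]\,\gamma_{m+1}\mathcal F}.$$
So the image of $a$ in $H_2(R)$ is represented by an element of $\mathcal S\cap\gamma_{m+1}\mathcal F$.

By Lemma 2.1, this element is a product $\prod_l[\zeta_l,\zeta_l']$, where $\zeta_l$ and $\zeta_l'$ are conjugates of generators of the same colour. Their images $z_l,z_l'\in R$ are meridians of the same colour, and $\prod_l[z_l,z_l']=1$. Under Hopf's isomorphism, the image of $a$ in $H_2(R)$ is the class of the closed surface defined by this relation.

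Apply Lemma 4.1(T) to all these pairs, for all the given classes at once. Let $\widetilde U$ be the base component of the preimage of $U$ in $\widetilde N$. The map $\psi$ lifts to $\tilde\psi\colon\widetilde Y\to\widetilde U$, and the tori lift to tori $T_l$ in $\widetilde U$.

In $\pi_1\widetilde U$ each commutator $[\psi_*z_l,\psi_*z_l']$ is trivial. So the map of the closed surface to $K(\pi_1\widetilde U,1)$ factors, up to homotopy, through the wedge of the corresponding tori. Hence, with suitable orientations, the class
$$\tilde\psi_*a-\sum_l[T_l]\in H_2(\widetilde U)$$
vanishes in $H_2(\pi_1\widetilde U)$. By Hopf's exact sequence, it comes from $\pi_2\widetilde U=\pi_2U$. Its image in $H_2(\widetilde N)$ is that of $a$, because $\psi\simeq\varphi|Y$ and the tori are null-homotopic in $N$. ∎

**Proof of Theorem B.**

*(a) implies (b) and (c).* Take a regular neighbourhood of the embedded pairs, joined to the base point along disjoint embedded whiskers. It is simply connected, so all its second homology is spherical and lies in $\phi_\omega$.

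*(c) implies (b).* This is Proposition 6.1, which also gives the statement about $\phi_{m+1}$.

*(b) implies (a).* Represent the family by framed generic immersions in $V$. Since $\lambda(a_i,b_i)=1$, the spheres $a_i$ and $b_i$ have a positive intersection point whose element of $\pi$ is trivial. Remove a small open ball around one such point for each $i$, obtaining $N^\circ$.

The spheres become $2n$ discs in $N^\circ$ with vanishing $\lambda$ and $\mu$. Parallel copies of $b_i$ and $a_i$ avoiding the balls are framed algebraic duals for them. This admissible system lies in the $\Gamma$-small open set $V\cap N^\circ$.

Apply Theorem A and put the balls back. We obtain framed embedded spheres in the given classes, meeting as in (a). A neighbourhood of each pair is a punctured $S^2\times S^2$, which gives the connected sum decomposition. ∎

**Proof of Corollary C.** Theorem B embeds the preferred basis. Surgery on the $a_i$ replaces each punctured $S^2\times S^2$ by a ball, so it preserves $\pi_1$. By the usual argument [W, Chapter 5], [FQ, §11.3], its trace is a normal bordism to a simple homotopy equivalence. ∎

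## 7. Remarks on the hypotheses

The disc embedding theorem is often stated with the hypothesis $\lambda(g_i,g_j)=0=\mu(g_i)$, and with no condition on the intersections among the $f_i$. Formula (1) with $S=-\Phi^*$, applied inside $V$, makes such a system admissible in $N$. So Theorem A also holds in that form, without the assertion about the homotopy classes of the discs.

Taking $\Gamma=\pi$, the counterexample of [O] therefore shows that goodness of $\Gamma$ cannot be omitted from Theorem A. Commensuration is used only to make the sets of colours and labels finite. I do not know whether it can be omitted.
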